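\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[mathscr]{eucal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclarePairedDelimiter\IP{\langle}{\rangle}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hp}{\mathscr H_\phi}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\Dd}{\mathscr D}
\newcommand{\db}{\bar\partial}
\newcommand{\sa}{\mathsf a}
\newcommand{\sB}{\mathsf b}
\newcommand{\HS}{\mathrm{HS}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
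\numberwithin{equation}{section}

\title{A Weyl law for the index of harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the negative eigenvalues of $-\Delta-|\nabla\phi|^2$, where $\phi$ is a harmonic map from a closed Riemann surface to a sphere. Their number is shown to be asymptotic to $\frac1{4\pi}\int|\nabla\phi|^2$, uniformly in the map and in the dimension of the sphere. This determines the optimal constants in the index--energy inequalities, previously known in genus zero. We also show that the Morse index of a complete minimal surface of given genus in $\R^3$ is asymptotic to its total curvature divided by $2\pi$. The proofs compare the number of negative eigenvalues with the index of a Cauchy--Riemann operator under a spectral condition of Atiyah--Patodi--Singer type.
\end{abstract}

\maketitle

\section{Introduction}

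\subsection{Motivation and background}

Let $M$ be a closed, connected Riemann surface of genus $\gamma$, with a fixed conformal metric. A non-constant harmonic map $\phi:M\to\mathbb S^n$ gives rise to the Schr\"odinger operator and the quadratic form
\[
\Hp=-\Delta-|\nabla\phi|^2,\qquad
q_\phi(u)=\int_M\big(|\nabla u|^2-|\nabla\phi|^2|u|^2\big).
\]
We write $N(\Hp,0)$ for the number of negative eigenvalues, also called the spectral index of $\phi$, and $N(\Hp,0_+)$ for the number of non-positive ones. These numbers describe the Morse index of minimal and constant mean curvature surfaces, and the position of a critical eigenvalue in the spectrum of a surface.

The semi-classical prediction for both numbers is
\[
\Phi\coloneqq\frac1{4\pi}\int_M|\nabla\phi|^2 .
\]
However, a harmonic map of large energy need not be semi-classical. Its energy may sit in bubbles of bounded energy, living on many different scales. Each bubble carries eigenvalues very close to zero, whose signs are decided by the interaction with the other bubbles. The problem we address is to find the optimal constants $c_\pm$ in
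\begin{equation}\label{eq:problem}
c_-\Phi-C\le N(\Hp,0)\le c_+\Phi+C .
\end{equation}

\subsubsection{Index and total curvature}

Let $\Sigma\subset\R^3$ be a complete, oriented, immersed minimal surface with total curvature $\int|K|=4\pi d\in(0,\infty)$. Its Gauss map extends to a holomorphic map $\phi:M\to\mathbb S^2$ of degree $d$ on the compactification, so that $\Phi=2d$. Fischer-Colbrie~\cite{FC} proved that the Morse index of $\Sigma$ equals $N(\Hp,0)$, and raised the question of relating it explicitly to the Gauss map.

Tysk~\cite{Ty} found a linear upper bound, and Grigor'yan, Netrusov and Yau~\cite{GNY} a linear lower bound. The best bounds in arbitrary genus that we know of are
\begin{equation}\label{eq:known}
\tfrac13(4d-2\gamma-1)\le N(\Hp,0)\le 4d+2\gamma-3 .
\end{equation}
The first is due to Chodosh and Maximo~\cite{CM} (see also~\cite{Ka1}), and the second to Ejiri and Micallef~\cite{EM}. The coefficients of $d$ differ by a factor of three.

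\subsubsection{General harmonic maps}

In genus zero, \eqref{eq:problem} is well understood. A generic rational map has index $2d-1$~\cite{MR,EK}. For all harmonic two-spheres, results of Ejiri~\cite{Ej} and Kotani~\cite{Ko} give $N(\Hp,0)=\Phi+O(\sqrt\Phi)$; see Karpukhin~\cite{Ka2}. These proofs use the algebraic description of harmonic two-spheres, which is not available in positive genus. There, the eigenvalue bound of Karpukhin, Nadirashvili, Penskoi and Polterovich~\cite{KNPP} gives $N(\Hp,0)\ge\Phi/(2\lfloor\frac{\gamma+3}2\rfloor)$.

\subsubsection{A hint from the Pauli operator}

Fournais, Frank, Goffeng, Kachmar and Sundqvist~\cite{FFGKS} counted eigenvalues exactly at another highly degenerate energy, the lowest Landau level. They write the quadratic form as the square of a Cauchy--Riemann operator plus a remainder. A spectral condition makes the remainder negative, and an index theorem counts the holomorphic functions that obey this condition. The answer is the magnetic flux.

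\subsubsection{Our aims}

We will use this idea to solve~\eqref{eq:problem} in every genus. Although $\Hp$ has no magnetic field, $\Phi$ is the flux of a bundle of infinite rank attached to $\phi$. This bundle is graded by the non-negative integers, and the far end of the grading takes over the role of the boundary in~\cite{FFGKS}.

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected Riemann surface and let $\varepsilon>0$. There is a constant $C=C(M,\varepsilon)$ such that, for every $n\geq1$ and every non-constant harmonic map $\phi:M\to\mathbb S^n$,
\[
(1-\varepsilon)\Phi-C\le N(\Hp,0)\le N(\Hp,0_+)\le(1+\varepsilon)\Phi+C .
\]
\end{theorem}

\begin{remark}
The constant has to depend on the conformal structure, and not only on the genus. On the torus $\R/2\pi k\Z\times\R/\ell\Z$ with $\ell\le2\pi$, the map $\phi(x,y)=(\cos x,\sin x)$ has $N(\Hp,0)=2k-1$ and $\Phi=k\ell/2$.
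\end{remark}

We do not obtain a rate in Theorem~\ref{thm:main}. For holomorphic maps there is an explicit one, which depends on the genus alone.

\begin{theorem}\label{thm:mero}
If $\phi:M\to\mathbb S^2$ is holomorphic of degree $d\ge1$, then
\[
2d-2\gamma-4\sqrt{(d+1)(\gamma+1)}\le N(\Hp,0)\le 2d+\gamma-1 .
\]
In particular, the Morse index of complete, oriented minimal surfaces in $\R^3$ of finite total curvature is asymptotic to $\frac1{2\pi}\int|K|$ as $\int|K|/(\gamma+1)\to\infty$.
\end{theorem}

This closes the gap between the coefficients of $d$ in~\eqref{eq:known}. In genus zero the upper bound is attained, and a loss of order $\sqrt d$ does occur~\cite{Ej,Ka2}.

\subsection{Applications: Constant mean curvature and critical metrics}

\begin{corollary}
Let $\Sigma$ be a conformal immersion of $M$ with constant mean curvature $H$ into $\R^3$ ($\kappa=0$) or $\mathbb S^3$ ($\kappa=1$), and put $\mathcal W=(H^2+\kappa)|\Sigma|$. As $\mathcal W\to\infty$ with $M$ fixed, the Jacobi operator of $\Sigma$ has index $\mathcal W/\pi+o(\mathcal W)$ and nullity $o(\mathcal W)$.
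\end{corollary}

\begin{proof}
The unit normal, left translated to the identity if $\kappa=1$, is a harmonic map to $\mathbb S^2$ with $|\nabla\phi|^2=|\mathrm{II}|^2+2\kappa$; see~\cite{RV,EFFR}. Hence $\Hp$, taken in the induced metric, is the Jacobi operator. The Gauss equation and the Gauss--Bonnet theorem give $\Phi=\mathcal W/\pi+2\gamma-2$.
\end{proof}

Let $0=\lambda_0(g)<\lambda_1(g)\le\cdots$ be the Laplace eigenvalues of a conformal metric $g$ on $M$. The next statement says that Weyl's law holds uniformly over all critical metrics, without any assumption on their geometry.

\begin{corollary}
For $k$ in an infinite set of integers, let $g_k$ be a conformal metric on $M$ which is critical for $\lambda_k(g)\operatorname{Area}(g)$ in its conformal class, in the sense of~\cite{EI}. Then
\[
\lambda_k(g_k)\operatorname{Area}(g_k)\underset{k\to\infty}{\sim}4\pi k,
\]
and the multiplicity of $\lambda_k(g_k)$ is $o(k)$.
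\end{corollary}

\begin{proof}
By~\cite{EI}, there is a harmonic map $\phi$ to a sphere whose components are $\lambda_k(g_k)$-eigenfunctions. Then $|\nabla\phi|_{g_k}^2=\lambda_k(g_k)$. Thus $\lambda_k(g_k)\operatorname{Area}(g_k)=4\pi\Phi$ and $N(\Hp,0)\le k<N(\Hp,0_+)$.
\end{proof}

\subsection{Conventions}

In a local coordinate $w=x+iy$ we identify the forms $f\,dw$ and $f\,d\bar w$ with their coefficient, and give them the squared norm $\int|f|^2\,dx\,dy$. Thus $\int_M|\nabla u|^2=4\norm{\partial u}^2=4\norm{\db u}^2$. We put
\[
V=|\partial\phi|^2,\qquad\text{so that}\qquad \int_MV=\pi\Phi .
\]
Inner products are linear in the first entry. Constants denoted by $C_0$ depend only on $M$. Constants denoted by $C$ may also depend on auxiliary choices, but never on $\phi$ or $n$.

We say that an estimate holds \emph{up to $k$ conditions} if it holds on a subspace of codimension at most $k$. A Hilbert--Schmidt operator $T$ satisfies
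\begin{equation}\label{eq:cheb}
\norm{Tf}^2\le\delta\norm f^2\quad\text{up to $\delta^{-1}\norm T_\HS^2$ conditions.}
\end{equation}
If $T$ maps a Hilbert space to sections of a bundle, with $|Tf(x)|\le C\norm f$ for all $x$, then every bundle map $E$ satisfies
\begin{equation}\label{eq:HS}
\norm{ET}_\HS^2\le C^2\int_M|E|_\HS^2 .
\end{equation}

\subsection{Overview of the paper}

Section~\ref{sec:identity} expresses $q_\phi$ as a difference of two squares on a flat Hilbert bundle. This bundle is the loop of flat connections of Uhlenbeck~\cite{Uh}, in the Grassmannian form used by Segal~\cite{Se}. For a constant potential in the plane, a closely related construction appears in the proof by Tang and Wang~\cite{TW} of P\'olya's inequality for simply connected domains.

For holomorphic maps the bundle reduces to one of finite rank, and Section~\ref{sec:mero} deduces Theorem~\ref{thm:mero} from the Riemann--Roch theorem. Holomorphic sections have long been used in this way for second variations; see Micallef and Moore~\cite{MM}.

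In infinite rank and genus at least two, there may be no holomorphic sections at all, and we must allow an error in the Cauchy--Riemann equation. After the preparations of Section~\ref{sec:prep}, we show in Section~\ref{sec:periods} that this error can decide the sign of $q_\phi$ only on a small subspace. The index is computed in Section~\ref{sec:index}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{An identity for the quadratic form}\label{sec:identity}

Split the trivial bundle $\C^{n+1}$ as $\C\phi\oplus\phi^\perp$. The trivial connection is $\nabla^0+\Omega$, where $\nabla^0$ preserves the splitting and $\Omega=d\phi\,\phi^{T}-\phi\,d\phi^{T}$ exchanges the summands. Define the Hilbert bundle
\[
\cL=\bigoplus_{j\in\Z}W_j,\qquad
W_j=\begin{cases}\C\phi,&j\text{ even},\\ \phi^\perp,&j\text{ odd}.\end{cases}
\]
We give it the unitary connection $\nabla=\partial+\db=\nabla^0+\Omega^{1,0}+\Omega^{0,1}$, where now $\Omega^{1,0}$ maps $W_j$ to $W_{j+1}$ and $\Omega^{0,1}$ maps $W_j$ to $W_{j-1}$.

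This connection is flat. The part of the curvature that preserves $j$ is the diagonal part of the curvature of the trivial connection. The parts that shift $j$ by $\pm1$ vanish because $\phi_{w\bar w}=-V\phi$ has no component in $\phi^\perp$.

In a parallel unitary frame, $\partial$ and $\db$ are the scalar operators acting on functions with values in a Hilbert space. Consequently, the usual local elliptic estimates hold with constants independent of $\phi$ and $n$.

Let $P_0$ and $P_1$ be the orthogonal projections onto $\bigoplus_{j\ge0}W_j$ and $\bigoplus_{j\ge1}W_j$, and put $\cE=\Ran P_0$. Let $e$ be the section $\phi$ of $W_0$. Then
\[
\partial e\in W_1,\qquad \db e\in W_{-1},\qquad |\partial e|^2=|\db e|^2=V,\qquad \partial\db e=\db\partial e=-Ve .
\]
For a section $U$ of $\cE$ we always write $u=\IP{U,e}$, and we set
\[
\sa U=P_0\db U,\qquad \sB U=P_1\partial U .
\]
The grading shows that
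\begin{equation}\label{eq:split}
\db U=u\,\db e+\sa U,\qquad \partial U=(\partial u)e+\sB U .
\end{equation}

\begin{proposition}\label{prop:identity}
Every $U\in H^1(\cE)$ satisfies
\begin{equation}\label{eq:identity}
\tfrac14q_\phi(u)=\norm{\sa U}^2-\norm{\sB U}^2
\end{equation}
and, in any local coordinate,
\begin{equation}\label{eq:compat}
\partial\,\sa U-\db\,\sB U=(\partial\db u+Vu)e .
\end{equation}
\end{proposition}

\begin{proof}
By flatness, $\norm{\db U}=\norm{\partial U}$ and $\partial\db U=\db\partial U$. Insert~\eqref{eq:split} in these two equalities.
\end{proof}

The operator $\sa$ commutes with multiplication by meromorphic functions, while $\sB$ does not. We will exploit this through the following lemma.

\begin{lemma}\label{lem:indep}
Let $z$ be a non-constant meromorphic function, and let $U_0,\dots,U_p$ be smooth sections of $\cE$ with $\sa U_i=\sB U_i=0$. Assume that each $z^pU_i$ tends to zero at the poles of $z$, and that $\sum_iz^iU_i=0$. Then all $U_i$ vanish.
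\end{lemma}

\begin{proof}
Put $f_r=\sum_i(z^i)^{(r)}u_i$, with derivatives taken with respect to $z$. These functions are continuous on $M$ and vanish at the poles of $z$. By~\eqref{eq:compat}, $\partial\db u_i=-Vu_i$. Hence, wherever $z$ is a coordinate,
\[
\partial\db f_r=\db f_{r+1}-Vf_r .
\]
If $f_r=0$, then $f_{r+1}$ is holomorphic on $M$, and therefore zero. Since $f_0=0$, all $f_r$ vanish, and this triangular system gives $u_i=0$. By~\eqref{eq:split}, $U_i$ is parallel. It has a zero, so it vanishes.
\end{proof}

\section{Holomorphic maps}\label{sec:mero}

\begin{proof}[Proof of Theorem~\ref{thm:mero}]
Let $L\subset W_1$ be the isotropic line bundle $\phi^*T^{1,0}\mathbb S^2$. It has degree $2d$ and contains $\partial e$. Since $\Omega^{1,0}L=0$, the operators $\sa$ and $\sB$ act within $\cE'=\C e\oplus L$, and in this proof we restrict them to $\cE'$.

\textbf{Step 1.} (Upper bound.)
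For a section $Y$ of $L$ we have $\sB(ue+Y)=\partial Y+u\,\partial e$. The cokernel of $\partial$ on $L$ is the space of holomorphic $L$-valued one-forms, which has dimension $2d+\gamma-1$. Up to this many conditions on $u$, we can solve $\sB(ue+Y)=0$. Then $q_\phi(u)\ge0$ by~\eqref{eq:identity}.

\textbf{Step 2.} (Lower bound.)
The operator $\sa$ is a holomorphic structure on $\cE'$. By the Riemann--Roch theorem, $h\coloneqq\dim\Ker\sa\ge2d+2-2\gamma$. Put $\mathcal S=\Ker\sa\cap\Ker\sB$. By~\eqref{eq:identity} and the variational principle,
\[
N(\Hp,0)\ge h-\dim\mathcal S .
\]
Choose a meromorphic function $z$ with a single pole, of order $\ell\le\gamma+1$, and an integer $p\ge0$. The sections in $\mathcal S$ that vanish to order $p\ell+1$ at the pole form a subspace $\mathcal S'$ of codimension at most $2(p\ell+1)$. By Lemma~\ref{lem:indep}, the map $(U_i)\mapsto\sum z^iU_i$ embeds $(\mathcal S')^{p+1}$ in $\Ker\sa$. Therefore
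\[
N(\Hp,0)\ge\frac{ph}{p+1}-2p\ell-2\ge2d-2\gamma-\frac{2(d+1)}{p+1}-2p(\gamma+1).
\]
Take $p=\lfloor\sqrt{(d+1)/(\gamma+1)}\rfloor$.
\end{proof}

\section{Auxiliary estimates}\label{sec:prep}

\subsection{A rough upper bound}

For an open set $O\subset M$, put $\mu(O)=\int_O(V+\Phi)$. Note that $\mu(M)\le C_0\Phi$. The next lemma adapts the heat kernel method of Cheng and Tysk~\cite{CT}.

\begin{lemma}\label{lem:rough}
Let $F$ be a Hermitian holomorphic line bundle with Chern connection $\partial_F+\db$, and let $A\subset O$ be compact. Then
\[
\int_AV|v|^2\le\tfrac14\norm{\partial_Fv}^2\qquad(v\in H^1(F)),
\]
up to $C_0\mu(O)+C$ conditions. Here $C$ depends on $F$, $A$ and $O$.
\end{lemma}

\begin{proof}
The Hopf differential $Q=\partial\phi\cdot\partial\phi$ is holomorphic and $|Q|\le V$. Holomorphic quadratic differentials form a finite-dimensional space, so $|Q|\le C_0\Phi$ pointwise.

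Fix a cover of $M$ by $k_0$ coordinate discs $O_a$, each relatively compact in a larger chart. On $O_a$, put $s=\sqrt\Phi$ and
\[
X=\Big(\phi,\ \operatorname{Re}\int(s-Q/s)\,dw,\ \operatorname{Re}\int i(s+Q/s)\,dw\Big).
\]
Then $X_w\cdot X_w=0$ and $V<|X_w|^2\le V+C_0\Phi$. Thus $X$ is a conformal immersion into $\R^{n+3}$. Its mean curvature vector has length $2V/|X_w|^2\le2$.

In the induced metric, the Michael--Simon inequality~\cite{MS} gives $\norm f_{L^2}\le c\int(|\nabla f|+|f|)$ for compactly supported $f$, with an absolute constant $c$. By Nash's argument, the Dirichlet heat kernel is at most $c'/\tau$ for times $\tau\le1$. Hence $O\cap O_a$ has at most $C_0\lambda\mu(O)$ Dirichlet eigenvalues below $\lambda\ge1$. Up to this many conditions,
\begin{equation}\label{eq:local}
\int V|f|^2\le\frac1{2\lambda}\int|\nabla f|^2\qquad(f\in H^1_0(O\cap O_a)).
\end{equation}

Choose $\theta_a\in C_c^\infty(O\cap O_a;[0,1])$ with $\sum\theta_a^2\ge1$ on $A$. In unitary frames of $F$,
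\[
\sum_a\int|\nabla(\theta_av)|^2\le12k_0\norm{\partial_Fv}^2+C\norm v^2 .
\]
Apply~\eqref{eq:local} to each $\theta_av$, with $\lambda=48k_0$. We obtain $\int_AV|v|^2\le\frac18\norm{\partial_Fv}^2+C\norm v^2$. The last term is at most $\frac18\norm{\partial_Fv}^2$ up to a number of conditions independent of $\phi$.
\end{proof}

Taking $F$ trivial and $A=O=M$, we see that $N(\Hp,0_+)\le C_0(\Phi+1)$. This proves Theorem~\ref{thm:main} when $\Phi<1$. \emph{From now on we assume that $\Phi\ge1$.}

If $F$ has negative curvature, the flatness of $\cL$ gives the Bochner--Kodaira identity
\begin{equation}\label{eq:BK}
\norm{\db Z}^2=\norm{\partial_FZ}^2+\int_MB|Z|^2\qquad(Z\in H^1(\cL\otimes F)),
\end{equation}
where the function $B>0$ depends only on $F$.

\begin{lemma}\label{lem:coercive}
\begin{enumerate}
\item If $F$ has negative curvature, then $\norm Z\le C\norm{\sa Z}$ for $Z\in H^1(\cE\otimes F)$, up to $C_0\Phi+C$ conditions.
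\item Let $A\subset O$ be a finite disjoint union of closed discs. Then $\norm Y\le C\norm{P_1\db Y}$ for smooth sections $Y$ of $\Ran P_1$ supported in $A$, up to $C_0\mu(O)+C$ conditions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $v=\IP{Z,e}$. By~\eqref{eq:split} and~\eqref{eq:BK},
\[
\norm{\sa Z}^2+\int V|v|^2\ge\norm{\partial_Fv}^2+\int B|Z|^2 .
\]
Now apply Lemma~\ref{lem:rough} with $A=M$.

(2) We have $\db Y=P_1\db Y-fe$, with the $(0,1)$-form $f=\IP{Y,\partial e}$. Up to $\gamma$ conditions, $f=\db v$ for a unique function $v$ of mean zero. Impose on $v$ the conditions of Lemma~\ref{lem:rough}. Since $Y\perp e$, we have $\partial f=\IP{\partial Y,\partial e}$. Hence
\[
\norm f^2=-\int\bar v\,\IP{\partial Y,\partial e}\le\tfrac12\norm{\partial v}\norm{\partial Y}=\tfrac12\norm f\norm{\db Y}.
\]
It follows that $\norm{\db Y}^2\le\frac43\norm{P_1\db Y}^2$. The Poincar\'e inequality on the discs finishes the proof.
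\end{proof}

\subsection{A slowly varying cut-off}

The projection $P_0$ has energy $\int|\partial P_0|_\HS^2=\pi\Phi$. A modification of small rank reduces this energy substantially.

\begin{lemma}\label{lem:eta}
There is a smooth self-adjoint bundle map $\eta$ with $0\le\eta\le P_1$ such that
\begin{gather}
\partial\eta=(\partial\eta)P_0,\qquad\db\eta=(\db\eta)P_1,\label{eq:eta1}\\
\tr(P_0-\eta)\le2\sqrt\Phi,\qquad\int_M|\nabla\eta|_\HS^2\le C_0\sqrt\Phi .\label{eq:eta2}
\end{gather}
\end{lemma}

\begin{proof}
We use the harmonic sequence of $\phi$ and its Pl\"ucker relations; compare Wolfson~\cite{Wo}. Note that a Hilbert bundle with a smooth $\db$-operator has local holomorphic frames, by a Neumann series on small discs.

Put $E_0=\Ker P_0$, $L_0=\C e$ and $E_1=E_0\oplus L_0$. Suppose that $E_{j-1}\subset E_j$ are holomorphic subbundles of $\cL$, that $L_{j-1}=E_j\ominus E_{j-1}$ is a line bundle, and that $\partial E_{j-1}\subset E_j$. This is true for $j=1$. By flatness, $\partial$ induces a holomorphic one-form $\sigma_j$ with values in $\operatorname{Hom}(E_j/E_{j-1},\cL/E_j)$.

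If $\sigma_j=0$, we put $E_{i}=E_j$ and $\sigma_i=0$ for all $i\ge j$. Otherwise the zeros of $\sigma_j$ have finite order, and its image lies in a holomorphic line subbundle $E_{j+1}/E_j$. This continues the induction.

Let $P_j$ be the orthogonal projection onto $E_j^\perp$. Then $\partial P_j=-\sigma_j$, regarded as a map $L_{j-1}\to L_j$ and extended by zero. Put $\Phi_j=\frac1\pi\int|\sigma_j|^2$, so that $\Phi_1=\Phi$. If $\sigma_j\ne0$, then
\[
\Phi_j-\Phi_{j+1}=\deg L_j\ge\deg L_{j-1}-(2\gamma-2).
\]
The equality is the Gauss equation for $L_j\subset\cL$. The inequality holds because $\sigma_j$ is holomorphic. Since $\deg L_0=0$, we get $\Phi_j\le\Phi+\gamma j^2$ for all $j$.

Let $J=\lceil\sqrt\Phi\rceil$ and $\eta=J^{-1}\sum_{j=1}^JP_j$. Then $P_0-\eta$ has rank at most $J$. We also have $\partial\eta=P_1(\partial\eta)P_0$ and $\db\eta=(\partial\eta)^*$, which gives~\eqref{eq:eta1}. The $\sigma_j$ are mutually orthogonal in the Hilbert--Schmidt sense, so
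\[
\int|\partial\eta|_\HS^2=\frac\pi{J^2}\sum_{j=1}^J\Phi_j\le\pi\Big(\frac\Phi J+\gamma J\Big).\qedhere
\]
\end{proof}

\section{Periods}\label{sec:periods}

\subsection{The auxiliary data}\label{subsec:data}

Fix an integer $p\ge1$ and a non-constant meromorphic function $z$. Let $S$ be the set of its poles and critical points, and let $\ell$ be the largest order of a pole. Choose disjoint coordinate discs $\{|t|<3\}$ centered at the points of $S$. Let $O$ be their union, and let $A$ be the union of the discs $\{|t|\le2\}$. Fix a smooth cut-off $\theta$, supported in the interior of $A$ and equal to one for $|t|\le1$.

Put $\varrho=|t|$ on $O$ and $\varrho=3$ elsewhere, and write
\[
\norm f_k=\norm{\varrho^{-k}f}.
\]
For $k\ge1$, we regard sections of $\cL\otimes\mathcal O(-kS)$ as sections of $\cL$ divisible by $t^k$. We give $\mathcal O(-kS)$ a metric of negative curvature. The resulting $L^2$-norm is equivalent to $\norm\cdot_k$.

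For $m\ge2$, let $\mathcal C_m$ consist of the $\cL^*$-valued one-forms $c$ on $M\setminus S$ that are sums of a holomorphic and an anti-holomorphic form and satisfy $\norm c_{-m}<\infty$. This is a Hilbert space. Its elements are closed and obey $|c|\le C\varrho^{-m}\norm c_{-m}$.

\begin{lemma}\label{lem:algebra}
There is an integer $m_1\ge1$, depending only on $M$, $z$ and $p$, with the following property. Put $m=m_1+p\ell+1$. Every $\mathbf c=(c_0,\dots,c_p)\in\mathcal C_m^{p+1}$ can be written on $M\setminus S$ as
\[
c_i=\nabla\psi_i+z^i\beta\qquad(0\le i\le p),
\]
where $\psi_i$ and $\beta$ are smooth, depend linearly on $\mathbf c$, and satisfy
\[
|\psi_i|\le C\varrho^{1-m}\norm{\mathbf c},\qquad|\beta|\le C\varrho^{-m_1}\norm{\mathbf c}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} (Reduction to poles of bounded order.)
Fix $m_0\ge1$ with $m_0\#S>2\gamma-2$, and let $c\in\mathcal C_m$ with any $m>m_0$. Integrate the Laurent series of $c$, using $d\bar t/\bar t=d\log|t|^2-dt/t$. On each punctured disc this gives $c=\nabla\psi+\xi\,dt/t$, with $\xi$ parallel and $\psi=O(\varrho^{1-m})$.

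The $(0,1)$-part of $c'=c-\nabla(\theta\psi)$ is smooth and vanishes near $S$. By the choice of $m_0$, H\"ormander's $L^2$-estimate applies on $\cL^*\otimes\mathcal O(m_0S)$. Its constant does not depend on $\cL$, since $\cL$ is flat. Let $\psi'$ be the minimal solution of $\db\psi'=(c')^{0,1}$ in this bundle. Then $c'-\nabla\psi'$ is closed and of type $(1,0)$. It is therefore meromorphic, with poles of order at most $m_0+1$ on $S$. All these operations are linear, and they are uniformly bounded by local elliptic estimates.

\textbf{Step 2.} (A differential formula.)
It remains to treat meromorphic forms $c_i=g_i\,dz$ with poles of order at most $m_0+1$. Solve the triangular system
\[
\sum_{r=0}^i(z^i)^{(r)}f_r=g_i\qquad(0\le i\le p),
\]
and put $\beta=\sum_r(-1)^rf_r^{(r)}\,dz$. Each difference $(z^i)^{(r)}f_r-(-1)^rz^if_r^{(r)}$ is the $z$-derivative of a bilinear expression in the derivatives of $z^i$ and $f_r$. Hence $c_i-z^i\beta=\nabla\psi_i$ with $\psi_i$ meromorphic.

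The poles of $\beta$ and $\psi_i$ lie in $S$. Their orders are bounded by some $m_1\ge m_0$ that does not depend on $m$, and the pointwise bounds follow from Cauchy's estimates.
\end{proof}

\subsection{Sections controlled by their periods}

Fix $m$ as in Lemma~\ref{lem:algebra}, and put
\[
\mathcal X=\{U\in H^1(\cE):\norm U_m+\norm{\nabla U}_{m-1}<\infty\}.
\]
Cutting off at distance $r$ from $S$, and letting $r\to0$, shows that sections supported away from $S$ are dense in $\mathcal X$. For $U\in\mathcal X$ we define the \emph{period functional} $\cP U\in\mathcal C_m^*$ by
\[
\cP U(c)=\int_Mc\wedge(\nabla\eta)U .
\]
Since $c$ is closed and $\eta=\eta P_0=\eta P_1$, Stokes' theorem gives
\begin{equation}\label{eq:period}
\cP U(c)=
\begin{cases}
-\int c\wedge\eta\,\sa U&\text{if $c$ is holomorphic and }\norm{\sa U}_m<\infty,\\[2pt]
-\int c\wedge\eta\,\sB U&\text{if $c$ is anti-holomorphic and }\norm{\sB U}_m<\infty .
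\end{cases}
\end{equation}
There is no contribution from $S$, because $|c||U|\in L^2$ and the gradients of the cut-offs are bounded in $L^2$.

\begin{proposition}\label{prop:few}
Let $\Lambda\ge1$, and let $\mathcal S\subset\mathcal X$ be a subspace on which
\begin{equation}\label{eq:controlled}
\norm{\sa U}_{m-1}^2+\norm{\sB U}_{m-1}^2\le\Lambda\norm{\cP U}^2 .
\end{equation}
Then $\dim\mathcal S\le C_0\Phi/p+C\Lambda\sqrt\Phi$.
\end{proposition}

\begin{proof}
For $(U_0,\dots,U_p)\in\mathcal S^{p+1}$, put
\[
Z=\sum_iz^iU_i,\qquad I=\sum_i\big(\norm{\sa U_i}_{m-1}^2+\norm{\sB U_i}_{m-1}^2\big).
\]
By the choice of $m$, we have $Z\in H^1(\cE\otimes\mathcal O(-m_1S))$. Moreover, $\sa Z=\sum z^i\sa U_i$. Lemma~\ref{lem:coercive}(1) yields
\begin{equation}\label{eq:Z}
\norm Z_{m_1}^2\le CI\quad\text{up to $C_0\Phi+C$ conditions.}
\end{equation}
The point is that these conditions concern the single section $Z$, so that $C_0$ does not grow with $p$.

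Lemma~\ref{lem:algebra}, Stokes' theorem and~\eqref{eq:eta1} give
\[
\sum_i\cP U_i(c_i)=\sum_i\int\psi_i\big(\partial\eta\wedge\sa U_i+\db\eta\wedge\sB U_i\big)+\int\beta\w\!\wedge(\nabla\eta)Z .
\]
By~\eqref{eq:HS} and~\eqref{eq:eta2}, the map
\[
\mathbf c\mapsto\big((\varrho^{m-1}\psi_i\nabla\eta)_i,\ \varrho^{m_1}\beta\wedge\nabla\eta\big)
\]
has squared Hilbert--Schmidt norm at most $C\sqrt\Phi$. Applying~\eqref{eq:cheb} to its transpose, we get
\begin{equation}\label{eq:small}
\sum_i\norm{\cP U_i}^2\le\delta\big(I+\norm Z_{m_1}^2\big)\quad\text{up to $C\delta^{-1}\sqrt\Phi$ conditions.}
\end{equation}

Take $\delta=(C\Lambda)^{-1}$ with $C$ large. Together, \eqref{eq:controlled}, \eqref{eq:Z} and~\eqref{eq:small} imply $I\le I/2$. Thus $I=0$ and $Z=0$. The $U_i$ are then smooth, by ellipticity of $\sa$, and they are $O(\varrho^m)$. Lemma~\ref{lem:indep} shows that they vanish. We conclude that
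\[
(p+1)\dim\mathcal S\le C_0\Phi+C\Lambda\sqrt\Phi .\qedhere
\]
\end{proof}

\section{Computing the index}\label{sec:index}

\subsection{The spectral condition}

Let $F=\mathcal O(-mS)$ and $\mathsf H=L^2(\Lambda^{0,1}\otimes\cL\otimes F)$, with inner product $\IP{\cdot,\cdot}_F$. By~\eqref{eq:BK}, the operator $\db:H^1(\cL\otimes F)\to\mathsf H$ is bounded from below, uniformly in $\phi$. Let $\cA$ be the orthogonal complement of its range, and let $\Pi$ be the projection onto $\cA$. Define $G:\mathsf H\to H^1(\cL\otimes F)$ by
\[
G\db=1,\qquad\db G=1-\Pi .
\]
Each $h\in\cA$ determines a holomorphic form $c_h\in\mathcal C_m$ such that
\[
\IP{f,h}_F=\int c_h\wedge f\quad(f\in\mathsf H),\qquad \norm{c_h}_{-m}\le C\norm h_F .
\]
In particular, $h$ is smooth, and each of its derivatives is bounded by $C\norm h_F$. Regarded as an $\cL$-valued form, it satisfies
\begin{equation}\label{eq:hbound}
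|h|\le C\varrho^m\norm h_F,\qquad|\nabla h|\le C\varrho^{m-1}\norm h_F .
\end{equation}

We abbreviate $P=P_0$ and $P^\perp=1-P$, and consider the Toeplitz operator $T=\Pi P\Pi$ on $\cA$. Put
\[
R=\mathbf 1_{(1/2,1]}(T),\qquad\cA_+=\Ran R,\qquad\cA_-=\cA\ominus\cA_+ .
\]
The projection $R$ is our counterpart of the Atiyah--Patodi--Singer projection in~\cite{FFGKS}. It defines two operators,
\begin{align*}
\Dd_+&:H^1(P\cL\otimes F)\oplus\cA_+\to P\mathsf H,&\Dd_+(U,h)&=\sa U+Ph,\\
\Dd_-&:H^1(P^\perp\cL\otimes F)\oplus\cA_-\to P^\perp\mathsf H,&\Dd_-(Y,h)&=\db Y+P^\perp h .
\end{align*}
They are the diagonal blocks of the isomorphism $\Dd(U,h)=\db U+h$ from $H^1(\cL\otimes F)\oplus\cA$ to $\mathsf H$.

\begin{proposition}\label{prop:index}
The operators $\Dd_\pm$ are Fredholm, $\Dd_-$ is injective, and
\[
\ind\Dd_+=-\ind\Dd_-,\qquad|\ind\Dd_+-\Phi|\le C\sqrt\Phi .
\]
\end{proposition}

\subsection{Two traces}

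By~\eqref{eq:split}, the bundle map $\db P$ is $\IP{\cdot,e}\,\db e$. It has rank one and norm $\sqrt V$, and it satisfies $\db P=P^\perp(\db P)P$.

\begin{lemma}\label{lem:trace1}
The operator $(R-P)\Pi$ is trace class, and $|\Tr(R-P)\Pi|\le C\sqrt\Phi$.
\end{lemma}

\begin{proof}
Since $\Pi\db=0$, we have
\[
\Xi\coloneqq\Pi P(1-\Pi)=\Pi P\db G=-\Pi(\db P)G .
\]
The operator $(\db P)^*\Pi$ maps $\mathsf H$ continuously to the smooth sections of a line bundle. It is therefore trace class, and so is $\Xi$. Moreover,
\[
(R-P)\Pi=(R-T)\Pi-\Xi^*,\qquad|R-T|\le2T(1-T)=2\Xi\Xi^*,\qquad\Tr\Xi=0 .
\]
It remains to show that $\norm\Xi_\HS^2\le C\sqrt\Phi$. This follows from
\[
\Xi=\Pi(P-\eta)(1-\Pi)-\Pi(\db\eta)G,
\]
by applying~\eqref{eq:HS} and~\eqref{eq:eta2} to the adjoints of the two terms.
\end{proof}

\begin{lemma}\label{lem:trace2}
The operator $\mathcal K=(\db P)GP^\perp$ is trace class, and $|\Tr\mathcal K-\Phi|\le C\sqrt\Phi$.
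\end{lemma}

\begin{proof}
We work in a fixed finite atlas, with parallel frames for $\cL$ and holomorphic frames for $F$. Let $f$ be supported in a compact part of a chart, let $\chi$ be a cut-off equal to one near that part, and let $\mathsf Cf$ be the Cauchy transform of $f$. Then
\[
Gf=\chi\,\mathsf Cf-G\big((\db\chi)\mathsf Cf\big).
\]
By elliptic regularity, the kernel of $G$ is thus smooth off the diagonal. Near the diagonal it equals
\[
\frac1{\pi(w-w')}+\Gamma(w,w'),
\]
where $\Gamma$ is smooth and bounded by $C$ in operator norm.

Let $\mathcal F$ be a local holomorphic frame of the holomorphic subbundle $\Ker P$, and write $P^\perp=\mathcal F\mathcal F'$ with $\mathcal F'$ smooth. Differentiating $P\mathcal F=0$ gives $(\db P)\mathcal F=0$ and $P\partial\mathcal F=-(\partial P)\mathcal F$. Hence
\[
\frac{\db P(w)\,P^\perp(w')}{w-w'}=-\db P(w)\,\frac{\mathcal F(w)-\mathcal F(w')}{w-w'}\,\mathcal F'(w')
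\]
is smooth. Its trace on the diagonal is $\tr(\db P\,\partial P)=V$.

Thus $\mathcal K$ has a smooth kernel, and its range lies in the sections of a bundle of finite rank. It is trace class, and
\[
\Tr\mathcal K=\frac1\pi\int V+\int\tr\big((\db P)\Gamma P^\perp\big).
\]
The first term is $\Phi$. The second is bounded by $C\int\sqrt V\le C\sqrt\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
We argue as for the index of a pair of projections~\cite{ASS}. The idempotent $\tilde P=\Dd(P\oplus R)\Dd^{-1}$ on $\mathsf H$ equals
\[
\tilde P=\db\circ PG+R\Pi=P+(\db P)G+(R-P)\Pi .
\]
With respect to $\mathsf H=P\mathsf H\oplus P^\perp\mathsf H$, write
\[
\tilde P=\begin{pmatrix}1-X_1&b\\b'&X_2\end{pmatrix}.
\]
By Lemmas~\ref{lem:trace1} and~\ref{lem:trace2}, the operators $X_1$, $X_2$ and $b$ are trace class. The relation $\tilde P^2=\tilde P$ gives $bb'=X_1-X_1^2$ and $b'b=X_2-X_2^2$.

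Under $\Dd$, the operator $\Dd_+$ becomes $P:\Ran\tilde P\to\Ran P$. It has the parametrix $\tilde P$, with remainders $\tilde PP^\perp$ on $\Ran\tilde P$ and $X_1$ on $\Ran P$. The square of the first remainder is $\tilde PX_2P^\perp$, which has trace $\Tr X_2^2$. When the squares of the remainders are trace class, the index is the difference of their traces~\cite[Proposition~19.1.14]{Ho}. Since $\Tr bb'=\Tr b'b$, we obtain
\[
\ind\Dd_+=\Tr X_2^2-\Tr X_1^2=\Tr X_2-\Tr X_1=\Tr\mathcal K+\Tr(R-P)\Pi .
\]
The two lemmas give the estimate for $\ind\Dd_+$.

One off-diagonal block of $\Dd$ is $(Y,h)\mapsto Ph=-(R-P)\Pi h$, where $h\in\cA_-$, and this block is compact. Since $\Dd$ is invertible, $\Dd_-$ is Fredholm with the opposite index.

Finally, suppose that $\Dd_-(Y,h)=0$. Then
\[
\tfrac12\norm h_F^2\le\IP{P^\perp h,h}_F=-\IP{\db Y,h}_F=0 .
\]
Hence $h=0$, and $Y=0$ by~\eqref{eq:BK}.
\end{proof}

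\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $p$. By the Riemann--Roch theorem, there is a meromorphic function with no pole and no critical point in any given finite set. We can therefore choose $p$ sets of data as in Subsection~\ref{subsec:data}, independently of $\phi$, whose sets $O$ are pairwise disjoint. Given $\phi$, we use one for which
\[
\mu(O)\le\mu(M)/p\le C_0\Phi/p .
\]
Call a number \emph{negligible} if it is at most $C_0\Phi/p+C\sqrt\Phi$. Since $p$ is arbitrary and $C_0$ does not depend on it, it suffices to show that $\Phi-N(\Hp,0)$ and $N(\Hp,0_+)-\Phi$ are negligible.

\subsection{The lower bound}

Let $(U,h)\in\Ker\Dd_+$, so that $\sa U=-P_0h$. Since $\IP{P_0h,h}_F\ge\frac12\norm h_F^2$, the section $U$ determines $h$. By ellipticity, $U$ is $t^m$ times a smooth section, and so $U\in\mathcal X$.

By~\eqref{eq:cheb}, \eqref{eq:HS} and~\eqref{eq:eta2}, we have $\IP{(P_0-\eta)h,h}_F\le\frac14\norm h_F^2$ up to $C\sqrt\Phi$ conditions. Then~\eqref{eq:period} gives
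\[
\cP U(c_h)=\IP{\eta h,h}_F\ge\tfrac14\norm h_F^2,
\]
and hence
\begin{equation}\label{eq:low1}
\norm{\sa U}_{m-1}\le C\norm h_F\le C\norm{\cP U}.
\end{equation}

Since $\partial$ maps $\Ker P_0$ into $\Ker P_1$, equation~\eqref{eq:compat} yields
\[
P_1\db\,\sB U=P_1\partial\,\sa U=-P_1\partial h .
\]
Apply Lemma~\ref{lem:coercive}(2) to the smooth section $\theta t^{1-m}\sB U$, and use~\eqref{eq:hbound}. Up to a negligible number of conditions,
\begin{equation}\label{eq:low2}
\norm{\sB U}_{m-1}\le C\big(\norm{\sB U}+\norm h_F\big).
\end{equation}

Let $\mathcal T$ be the space of sections $U$ on which all these conditions hold. By Proposition~\ref{prop:index}, $\Phi-\dim\mathcal T$ is negligible. Split $\mathcal T=\mathcal T_-\oplus\mathcal S$, where the form $U\mapsto q_\phi(u)$ is negative definite on $\mathcal T_-$ and non-negative on $\mathcal S$.

On $\mathcal S$, the identity~\eqref{eq:identity} gives $\norm{\sB U}\le\norm{\sa U}\le C\norm h_F$. Together with~\eqref{eq:low1} and~\eqref{eq:low2}, this proves~\eqref{eq:controlled} with $\Lambda=C$. By Proposition~\ref{prop:few}, $\dim\mathcal S$ is negligible. The map $U\mapsto u$ is injective on $\mathcal T_-$, so the variational principle gives $N(\Hp,0)\ge\dim\mathcal T_-$. This proves the lower bound.

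\subsection{The upper bound}

\textbf{Step 1.} (Exact solutions near $S$.)
Let $\mathcal N_A$ be the non-positive spectral subspace of the Dirichlet realization of $\Hp$ in the interior $A^\circ$ of $A$. By Lemma~\ref{lem:rough}, its dimension is negligible.

Let $v$ lie in the non-positive spectral subspace of $\Hp$ and be $q_\phi$-orthogonal to $\mathcal N_A$. There is a unique $v_0\in H_0^1(A^\circ)$, orthogonal to $\mathcal N_A$, such that $u=v-v_0$ solves $\Hp u=0$ in $A^\circ$. We have
\[
q_\phi(u)=q_\phi(v)-q_\phi(v_0)\le0 .
\]
The map $v\mapsto u$ is injective, because $q_\phi(v_0)>0$ unless $v_0=0$.

We also require that $u=O(\varrho^m)$, which costs at most $m^2\#S$ conditions. In this way we obtain a space $\mathcal N$ of functions $u$ for which $N(\Hp,0_+)-\dim\mathcal N$ is negligible.

\textbf{Step 2.} (Lifting to $\cE$.)
Complex conjugation $W_j\to W_{-j}$ defines an anti-linear isometry $\mathcal J$ of $\cL$. It satisfies
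\[
\mathcal J\db=\partial\mathcal J,\qquad\mathcal Je=e,\qquad\mathcal JP^\perp=P_1\mathcal J .
\]
For $u\in\mathcal N$, the form $\bar u\,\db e$ belongs to $P^\perp\mathsf H$. By Proposition~\ref{prop:index}, up to $\Phi+C\sqrt\Phi$ conditions there is a unique pair $(Y,h)$ with $\Dd_-(Y,h)=-\bar u\,\db e$. Put
\[
U=ue+\mathcal JY,\qquad k=\mathcal Jh .
\]
Then $U\in\mathcal X$ depends linearly and injectively on $u$, and $\sB U=-P_1k$. Since $q_\phi(u)\le0$, the identity~\eqref{eq:identity} gives
\begin{equation}\label{eq:up1}
\norm{\sa U}\le\norm{\sB U}\le C\norm{\sB U}_{m-1}\le C\norm h_F .
\end{equation}

\textbf{Step 3.} (Control by the periods.)
We have $\IP{P_1k,k}_F=\IP{P^\perp h,h}_F\ge\frac12\norm h_F^2$, where the weight of $F$ is also used for $(1,0)$-forms. As in the lower bound, $\IP{\eta k,k}_F\ge\frac14\norm h_F^2$ up to $C\sqrt\Phi$ conditions. The functional $\IP{\cdot,k}_F$ is represented by an anti-holomorphic element of $\mathcal C_m$ of norm at most $C\norm h_F$. Hence~\eqref{eq:period} yields
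\begin{equation}\label{eq:up2}
\norm h_F\le C\norm{\cP U}.
\end{equation}

In $A^\circ$, the right side of~\eqref{eq:compat} vanishes, so
\[
\partial\,\sa U=\db\,\sB U=-P_1\db k-(\db P_1)k .
\]
Since $\int|\db P_1|_\HS^2=\pi\Phi$, we can use~\eqref{eq:HS}, and~\eqref{eq:cheb} with a large $\delta$, to get $\norm{(\db P_1)k}_m\le C\norm h_F$ up to $\Phi/p$ conditions. By~\eqref{eq:hbound} and~\eqref{eq:up1}, the $L^2$-section $Z=\theta\bar t^{1-m}\sa U$ then satisfies $\norm{\partial Z}\le C\norm h_F$ on the punctured discs. Points are removable for $L^2$-solutions of such an equation, so the Poincar\'e inequality gives $\norm Z\le C\norm h_F$. Using~\eqref{eq:up1} away from $S$, we arrive at
\begin{equation}\label{eq:up3}
\norm{\sa U}_{m-1}\le C\norm h_F .
\end{equation}

By~\eqref{eq:up1}, \eqref{eq:up2} and~\eqref{eq:up3}, the sections $U$ that meet all these conditions form a space on which~\eqref{eq:controlled} holds with $\Lambda=C$. Its dimension is negligible by Proposition~\ref{prop:few}. The number of conditions imposed on $\mathcal N$ exceeds $\Phi$ by a negligible amount. Therefore $N(\Hp,0_+)-\Phi$ is negligible, and the proof of Theorem~\ref{thm:main} is complete.\qed

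\end{document}
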